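# Nonlinear Landau damping in a uniform magnetic field: a sharp arithmetic criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Vlasov–Poisson system on $\mathbb T^3\times\mathbb R^3$ in a constant magnetic field $B\neq0$. We prove that nonlinear Landau damping holds uniformly on a Gevrey neighbourhood of the Maxwellian if and only if the direction of $B$ is badly approximable. This holds for every field strength and every Gevrey exponent $\gamma\in[1/3,1]$. When damping holds, the electric field decays like $\exp(-ct^{\gamma/3})$, and the exponent $\gamma/3$ is optimal.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with normalized measure, and let $B=b\,\mathbf e$ with $b>0$ and $|\mathbf e|=1$. We study

$$
\partial_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int F\,dv-1. \tag{1}
$$

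### Previous results

For $B=0$, Mouhot and Villani [MV] proved nonlinear Landau damping. The Gevrey range $\gamma>1/3$ was reached in [BMM], with a shorter proof in [GNR]. The endpoint $\gamma=1/3$ was reached in [IPWW].

For $B\ne0$, Bernstein [Ber] found that modes perpendicular to $B$ are undamped. Bedrossian and Wang [BW] treated the linearized equation with $B$ along a coordinate axis. They proved damping of the non-perpendicular modes and decomposed the others into standing waves. A spectral theory of the perpendicular modes is given in [CDRW].

Bedrossian's list of open problems [Bed, §6] names magnetic fields as an important direction and cites these two linear works. The preprint [Ma] states a nonlinear result for a different model. Its force kernel is perpendicular to $B$ and odd along $B$, which removes the perpendicular modes and excludes the Coulomb force. To my knowledge, no nonlinear damping theorem for (1) was known for any $B\neq0$.

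### New results

Write $k_\parallel=k\cdot\mathbf e$, $k_\perp=k-k_\parallel\mathbf e$ and

$$\beta_k=|k|^2\min(1,|k_\parallel|).$$

The direction $\mathbf e$ is **badly approximable** if $\inf_{k\in\mathbb Z^3\setminus0}\beta_k>0$. An example is $\mathbf e\parallel(1,2^{1/3},4^{1/3})$. These directions form a dense set of measure zero and full Hausdorff dimension [Sch].

We use the norms

$$\|f\|_{\lambda,\gamma}=\sum_{|\alpha|\le2}\big\|e^{\lambda\langle k,\eta\rangle^\gamma}\widehat{v^\alpha f}(k,\eta)\big\|_{L^2(\mathbb Z^3\times\mathbb R^3)}.$$

An *equilibrium* is a real function $\mu(v)$ of mass one, invariant under rotations about $\mathbf e$, with $\|\mu\|_{\lambda,1}<\infty$ for some $\lambda>0$. We write $F=\mu+f$. Initial perturbations $f_0$ are real and have zero mass. A *solution* has $\langle v\rangle^2f\in C_tH^s$ for all $s$.

Fix $\gamma\in[1/3,1]$ and $\lambda_0>0$. For the Maxwellian $\mu_0=(2\pi)^{-3/2}e^{-|v|^2/2}$, set

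$$\mathcal E_\varepsilon(t)=\sup\big\{\|E(s)\|_{L^2}:\ s\ge t,\ \ F(0)=\mu_0+f_0\ge0,\ \ \|f_0\|_{\lambda_0,\gamma}\le\varepsilon\big\}.$$

By convention this is $+\infty$ if one of these data has no global solution. When $B=0$, the theorems quoted above give $\mathcal E_\varepsilon(t)\to0$ for small $\varepsilon$.

**Theorem 1.** *Let $b>0$ be arbitrary.*

*(a) Suppose $\mathbf e$ is badly approximable. Then Theorem 2 below applies to $\mu_0$. For each sufficiently small $\varepsilon>0$ there are $c,C>0$ such that, for all large $t$,*

$$e^{-Ct^{\gamma/3}}\le\mathcal E_\varepsilon(t)\le e^{-ct^{\gamma/3}}.$$

*(b) Suppose $\mathbf e$ is not badly approximable. Then $\inf_t\mathcal E_\varepsilon(t)>0$ for every $\varepsilon>0$.*

*More precisely, if $k_\parallel=0$ for some $k\ne0$, then $\mu_0$ is a limit of positive steady states with $E\neq0$. Otherwise $\mu_0$ is a limit of positive equilibria that are linearly and nonlinearly unstable. Both limits are in the norm $\|\cdot\|_{\lambda_0,\gamma}$.*

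To state the general damping theorem, let $Jv=v\times B$ and $R(t)=e^{tJ}$. Let $T=2\pi/b$ be the gyroperiod, and let $\Phi_t$ be the flow of $\dot x=v$, $\dot v=Jv$. For $k\ne0$ define

$$\xi_k(t)=\int_0^tR(-s)k\,ds,\qquad K_k(t)=\frac{k\cdot\xi_k(t)}{|k|^2}\,\hat\mu(\xi_k(t)),\qquad D_k(\omega)=1+\int_0^\infty e^{i\omega t}K_k(t)\,dt .$$

The Penrose condition is

$$\inf_{k\ne0}\ \inf_{\operatorname{Im}\omega\ge0}|D_k(\omega)|>0. \tag{P}$$

**Theorem 2.** *Let $\mathbf e$ be badly approximable and let $\mu$ be an equilibrium satisfying (P). There are $\varepsilon_0,c,C>0$ with the following property. If $\varepsilon=\|f_0\|_{\lambda_0,\gamma}\le\varepsilon_0$, then (1) has a unique global solution, and for some $f_\infty$,*

$$|\rho_k(t)|\le C\varepsilon e^{-c(|k|+|k_\parallel|t)^\gamma},\qquad \|E(t)\|_{L^\infty}+\|f(t)\circ\Phi_t-f_\infty\|_{c,\gamma}\le C\varepsilon e^{-ct^{\gamma/3}}.$$

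The constants may depend on $B$. In the second case of Theorem 1(b), we disprove decay that is uniform on a ball of data. We do not claim that a single solution has a non-decaying field.

### Method

The starting point is the work of Lafitte and Maj [LM] on the response of a magnetized plasma to a prescribed field. They select the causal response by adding a damping and letting it tend to zero. They then treat all cyclotron resonances at once by reducing the response to a single gyration, following [QPD]. For $T$-periodic $P$, the underlying identity is

$$\int_0^\infty e^{izt}P(t)\,dt=\frac1{1-e^{izT}}\int_0^Te^{izt}P(t)\,dt,\qquad \operatorname{Im}z>0. \tag{2}$$

We apply this idea to the self-consistent field, uniformly as $k$ becomes perpendicular to $B$. One gyration contributes $O(|k|^{-2})$ to the response, and about $1/|k_\parallel|$ gyrations add coherently. The response therefore has size $1/\beta_k$. The same count controls the nonlinear echoes. When $1/\beta_k$ is unbounded, (2) produces the instability.

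The nonlinear scheme, an energy estimate coupled to a Volterra estimate, follows [BMM, GNR]. The last term of our weight is a variant of the endpoint weight of [IPWW]. Diophantine background fields have been used for a different purpose in magnetohydrodynamics [CZZ].

## 2. The causal response

Duhamel's formula along $\Phi_t$ gives, for $k\neq0$,

$$\rho_k+K_k*\rho_k=\hat f_0(k,\xi_k(t))+\mathcal N_k(t),\qquad \mathcal N_k(t)=-i\int_0^t\xi_k(t-s)\cdot\widehat{Ef}\big(s,k,\xi_k(t-s)\big)\,ds, \tag{3}$$

where $*$ is convolution on $[0,t]$. Note that $|k_\parallel|t\le|\xi_k(t)|\le|k|t$.

We use guiding-centre coordinates. Put $S(t)=t\,\mathbf e\otimes\mathbf e-b^{-2}JR(t)$, so that $S'=R$, and define

$$g(t,z,v)=f(t,z+S(t)v,R(t)v),\qquad \eta_k(t)=S(t)^{\mathsf T}k=k_\parallel t\,\mathbf e+b^{-2}R(-t)Jk .$$

The curve $\eta_k$ is a helix of radius $|k_\perp|/b$. It depends linearly on $k$, and $\eta_k(t)-\eta_k(s)=R(-s)\xi_k(t-s)$. Since $\hat f(t,k,\eta)=\hat g(t,k,\eta_k(t)+R(-t)\eta)$, we have

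$$\rho_k(t)=\hat g(t,k,\eta_k(t)),\qquad \hat f_0(k,\xi_k(t))=\hat g(0,k,\eta_k(t)),$$

and

$$\mathcal N_k(t)=-i\sum_{l\ne0}\int_0^t\xi_k(t-s)\cdot E_l(s)\ \hat g\big(s,k-l,\eta_k(t)-\eta_l(s)\big)\,ds. \tag{4}$$

The profile $g$ solves

$$\partial_tg+U\cdot\nabla_{z,v}(g+\mu)=0,\qquad U\cdot\nabla_{z,v}=E(t,z+Sv)\cdot R\,(\nabla_v-S^{\mathsf T}\nabla_z). \tag{5}$$

The real vector field $U$ is divergence free. It has the form $U=\sum_lU_l(t)e^{il\cdot z+i\eta_l(t)\cdot v}$, with $|U_l|\lesssim(1+t)|E_l|$.

**Lemma 3 (counting gyrations).** *If $k_\parallel\ne0$, then*

$$\sup_{\eta\in\mathbb R^3}\int_{\mathbb R}\langle\eta_k(t)-\eta\rangle^{-4}dt\le C_b\frac{|k|}{\beta_k}.$$

*Proof.* The integrand is at most $\langle k_\parallel t-\eta_\parallel\rangle^{-2}\langle\eta_k(t)_\perp-\eta_\perp\rangle^{-2}$. If $|k_\parallel|\ge|k|/2$, the first factor has integral at most $2\pi/|k|$, which suffices.

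Otherwise $|k_\perp|\ge|k|/2$. Let $\vartheta\in[-\pi,\pi]$ be the angle from a fixed ray containing $\eta_\perp$ to $\eta_k(t)_\perp$. Then

$$|\eta_k(t)_\perp-\eta_\perp|\ge\frac{|k_\perp||\vartheta|}{\pi b}.$$

So the second factor has integral at most $\pi^2/|k_\perp|$ over each period. The suprema of the first factor over successive periods sum to $O(1+1/|k_\parallel|)$. Multiplying these bounds proves the lemma. ∎

For an equilibrium, $\hat\mu$ decays exponentially, by Sobolev embedding. Hence $e^{\sigma_1|k_\parallel|t}|K_k(t)|\lesssim|k|^{-1}\langle\xi_k(t)\rangle^{-4}$ for some $\sigma_1>0$. Lemma 3 gives

$$\int_0^\infty e^{\sigma_1|k_\parallel|t}|K_k(t)|\,dt\lesssim\beta_k^{-1}. \tag{6}$$

From here to the end of Section 4, we assume the hypotheses of Theorem 2.

**Lemma 4 (uniform limiting absorption).** *There is $\sigma_0>0$ with the following property. Let $w>0$ be continuous and satisfy*

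$$w(t)\le C_0e^{\sigma_0|k_\parallel|(t-s)}w(s)\qquad(0\le s\le t).$$

*If $y,H$ are continuous and $y+K_k*y=H$ on $[0,t_1]$, then*

$$\|wy\|_{L^2(0,t_1)}\lesssim C_0\|wH\|_{L^2(0,t_1)},$$

*uniformly in $k$ and $t_1$.*

*Proof.* Put $\kappa=|k_\parallel|$. For $\sigma_0\le\sigma_1$, convexity gives $e^{\sigma_0\kappa t}-1\le(\sigma_0/\sigma_1)e^{\sigma_1\kappa t}$. By (6) and (P), we can fix $\sigma_0$ so that $|D_k(\omega-i\sigma_0\kappa)|\gtrsim1$ for all $k\neq0$ and $\operatorname{Im}\omega\ge0$.

Cut off $H$ at a time $t'\le t_1$ and solve the Volterra equation on $[0,\infty)$. This does not change $y$ on $[0,t']$. For a large damping $\nu=\operatorname{Im}\omega$, the Fourier–Laplace transform of $e^{\sigma_0\kappa t}y$ equals that of $e^{\sigma_0\kappa t}H$ divided by $D_k(\omega-i\sigma_0\kappa)$. This quotient lies in the Hardy space $H^2$ of the upper half-plane. The Paley–Wiener theorem lets us send $\nu\downarrow0$, and yields

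$$\int_0^{t'}e^{2\sigma_0\kappa t}|y|^2dt\lesssim\int_0^{t'}e^{2\sigma_0\kappa t}|H|^2dt\qquad\text{for every }t'\le t_1 .$$

By the layer-cake formula, any nonincreasing nonnegative weight may be inserted on both sides. Finally, $w(t)e^{-\sigma_0\kappa t}$ is within a factor $C_0$ of the nonincreasing function $\inf_{s\le t}w(s)e^{-\sigma_0\kappa s}$. ∎

## 3. Weights and echoes

Write $\tau=1+t$ and

$$N_k(t)=\langle k,\eta_k(t)\rangle=\big(1+|k|^2+b^{-2}|k_\perp|^2+k_\parallel^2t^2\big)^{1/2}.$$

Since $|k|^2|k_\parallel|\gtrsim1$, for $k\ne0$ we have

$$|k|+|k_\parallel|\tau\lesssim N_k(t)\lesssim|k|\tau,\qquad \tau\lesssim N_k(t)^3. \tag{7}$$

The profile $g(0)$ is obtained from $f_0$ by a fixed linear shear. So we can fix $\lambda\in(0,\sigma_0/4]$, independently of $f_0$, such that $\|g(0)\|_{4\lambda,\gamma}\lesssim\varepsilon$ and $\|\mu\|_{4\lambda,1}<\infty$. Define

$$\varphi(t,r)=\lambda\Big[r^\gamma+\tau^{-1/18}r^\gamma+\min\big(r^{1/3},\tau^{-1/4}r^{1/2}\big)\Big],\qquad a(t,r)=r^{24}e^{\varphi(t,r)}.$$

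The function $\varphi$ is nonincreasing in $t$. In $r$ it is increasing and concave, and it vanishes at $0$, so it is subadditive. For $r\ge1$ we have $r\partial_r\varphi\le\varphi\le3\lambda r^\gamma$.

Omitting $t$, we deduce that for $r,r_1,r_2\ge1$ with $r\le r_1+r_2$,

$$a(r)\lesssim a(r_1)a(r_2)\big(r_1^{-24}+r_2^{-24}\big). \tag{8}$$

If $|r-r_2|\le r_1\le r_2/2$, the mean value theorem gives

$$r_2\,|a(r)-a(r_2)|\lesssim r_1e^{\varphi(r_1)}\,a(r_2)\,r^{\gamma/2}r_2^{\gamma/2}. \tag{9}$$

For $0\le s\le t$ and $k,l\neq0$, use the abbreviations

$$N=N_k(t),\qquad \theta=\frac{t-s}{\tau},\qquad Q=\varphi(s,N)-\varphi(t,N)\ge0,\qquad M=\langle k-l,\eta_k(t)-\eta_l(s)\rangle .$$

The second term of $\varphi$, together with (7), gives

$$Q\gtrsim\theta\,\tau^{-1/18}N^{1/3}\gtrsim\theta N^{1/6}\gtrsim\theta\,\tau^{1/18}. \tag{10}$$

Either $1+s\ge\tau/2$ or $\theta\ge1/2$. Therefore

$$e^{-Q/2}\lesssim\Big(\frac{1+s}{\tau}\Big)^2. \tag{11}$$

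If $\tau\ge2N^{2/3}$, the minimum in $\varphi(t',N)$ equals its second entry whenever $1+t'\in[\tau/2,\tau]$. Hence

$$Q\gtrsim\theta\,\tau^{-1/4}N^{1/2}\qquad\text{if }\tau\ge2N^{2/3}. \tag{12}$$

**Lemma 5 (echo bound).** $\ e^{-Q/2}|\xi_k(t-s)|\lesssim M^{15}\min(\beta_k,\beta_l)$.

*Proof.* Put $m=k-l$ and $\kappa=|k_\parallel|$. We have

$$\eta_k(t)-\eta_l(s)=R(-s)\xi_k(t-s)+\eta_m(s).$$

Taking perpendicular and parallel parts gives

$$|\xi_k(t-s)_\perp|\lesssim M,\qquad |k_\parallel(t-s)+m_\parallel s|\le M. \tag{13}$$

As $\beta_k,\beta_l\gtrsim1$, it remains to bound $I=e^{-Q/2}\kappa(t-s)$ when $\kappa(t-s)>M$.

In this situation (13) forces $m\ne0$, so $|m_\parallel|\gtrsim M^{-2}$. It also gives $|m_\parallel|s\le2\kappa(t-s)$. Thus $1+s\lesssim M^2\kappa(t-s)$, and

$$\theta^{-1}\lesssim M^2(1+\kappa). \tag{14}$$

*Case 1: $\min(|k_\parallel|,|l_\parallel|)\le1$.* Then $\kappa\le2M$. By (7), $\kappa(t-s)\lesssim\theta N$. By (10) and (14),

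$$I\lesssim(\theta N^{1/6})^{-6}\,\theta N=\theta^{-5}\lesssim M^{15}.$$

*Case 2: $|k_\parallel|,|l_\parallel|>1$.* Then $\min(\beta_k,\beta_l)\gtrsim|k|^2M^{-2}$, so it suffices to show $I\lesssim M^6|k|^2$.

If $\tau\le2N^{2/3}$, then (7) gives $\tau\lesssim|k|^2$. By (13), $I\le M\tau\lesssim M|k|^2$.

Otherwise (7) and (12) give $Q\gtrsim\theta\tau^{1/4}\kappa^{1/2}$. By (14),

$$I\lesssim Q^{-4}\kappa\tau\theta\lesssim\theta^{-3}\kappa^{-1}\lesssim M^6\kappa^2\le M^6|k|^2.\qquad∎$$

## 4. Proof of Theorem 2

We first truncate the force by setting $E_l=0$ for $|l|>L$. The interaction is then smooth, and all derivatives of $E$ are bounded in terms of $L$ and $\|F(0)\|_{L^1}$. The usual iteration along characteristics [Dob] gives a global solution. Equation (5) holds, and (3)–(4) hold for $0<|k|\le L$. All constants below are independent of $L$.

Let $A$ be the Fourier multiplier $a(t,\langle k,\eta\rangle)$, and put $g_\alpha=v^\alpha g$. Define

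$$X(t)^2=\sum_{|\alpha|\le2}\|Ag_\alpha\|_{L^2}^2,\qquad \mathcal F(t)^2=\sum_la(t,N_l(t))^2|E_l(t)|^2,\qquad Y(t)=\|(1+s)^2\mathcal F(s)\|_{L^2(0,t)}.$$

The functions $\mathcal F$ and $Y$ are finite and continuous, because the sum over $l$ is finite. Also $X(0)\lesssim\varepsilon$.

Set $c_m(t)=\sup_\eta a(t,\langle m,\eta\rangle)|\hat g(t,m,\eta)|$. The weight varies by a bounded factor on each unit ball in $\eta$. Applying $H^2\subset L^\infty$ on these balls gives

$$\mathcal F(t)\le\|c_m(t)\|_{\ell^2_m}\lesssim X(t). \tag{15}$$

### Step 1. The energy estimate

*There is $\varepsilon_1>0$ such that, if $\mathcal F,Y\le\varepsilon_1$ on $[0,t_1]$, then on that interval*

$$X(t)\lesssim\varepsilon+Y(t). \tag{16}$$

Since $U$ is divergence free, (5) gives

$$\frac12\frac d{dt}\|Ag_\alpha\|^2+\big\||\partial_t\varphi|^{1/2}Ag_\alpha\big\|^2=-\big\langle[A,U\cdot\nabla]g_\alpha,Ag_\alpha\big\rangle+\big\langle A\big(g\,U\cdot\nabla v^\alpha-v^\alpha U\cdot\nabla\mu\big),Ag_\alpha\big\rangle. \tag{17}$$

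Write $\zeta=(k,\eta)$ and $\zeta_l=(l,\eta_l(t))$. Minkowski's and Young's inequalities give

$$\Big\|\sum_ld_l\,h(\zeta-\zeta_l)\Big\|_{L^2}\lesssim\min\big(\|d\|_{\ell^1}\|h\|_{L^2},\ \|d\|_{\ell^2}\|\langle\zeta\rangle^2h\|_{L^2}\big). \tag{18}$$

By (8) and (18), $\|A(Uh)\|\lesssim\tau\mathcal F\|Ah\|$ for any $h$. So the last term of (17) is $O(\tau\mathcal F(1+X)X)$.

Put $r=\langle\zeta\rangle$, $r_1=N_l(t)$ and $r_2=\langle\zeta-\zeta_l\rangle$. The Fourier transform of the commutator is bounded by

$$\sum_l|U_l|\,r_2\,|a(r)-a(r_2)|\,|\hat g_\alpha(\zeta-\zeta_l)|.$$

Where $r_1>r_2/2$, (8) gives $r_2|a(r)-a(r_2)|\lesssim a(r_1)a(r_2)r_2^{-23}$. By (18), this region contributes $O(\tau\mathcal FX^2)$ to (17).

Where $r_1\le r_2/2$, we use (9). By (7) and Cauchy–Schwarz,

$$\sum_l|U_l|N_le^{\varphi(t,N_l)}\lesssim\tau\mathcal F\Big(\sum_{l\neq0}N_l^{-46}\Big)^{1/2}\lesssim\tau^{-2}\mathcal F.$$

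So this region contributes $O(\tau^{-2}\mathcal F\|\langle\nabla\rangle^{\gamma/2}Ag_\alpha\|^2)$. Since $|\partial_t\varphi|\gtrsim\tau^{-19/18}r^\gamma$, the left side of (17) absorbs it when $\varepsilon_1$ is small.

We obtain $X'\lesssim\tau\mathcal F(1+X)$. As $\int_0^t(1+s)\mathcal F\,ds\le Y(t)$, Gronwall's lemma proves (16).

To justify the computation before $X$ is known to be finite, replace $\varphi(t,r)$ by $\varphi(t,\min(r,r_*))$ in $A$, keeping $\mathcal F$ unchanged. Then $A$ has finite order and (8) is unchanged. Estimate (9) and the lower bound on $|\partial_t\varphi|$ hold with $\min(r,r_*)$ and $\min(r_2,r_*)$ in the $\gamma$-dependent powers. The constants do not depend on $r_*$, so we may let $r_*\to\infty$ by monotone convergence.

### Step 2. The field estimate

*With $\bar X=\sup_{[0,t_1]}X$, we have*

$$Y(t_1)\lesssim\varepsilon+\bar X\,Y(t_1). \tag{19}$$

Put $w_k(t)=\tau^2a(t,N_k(t))$ and $u_k=w_k|E_k|$, so that $Y=\|u\|_{L^2_t\ell^2_k}$. By (11),

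$$w_k(t)\lesssim(1+s)^2e^{-Q/2}a(s,N_k(t)). \tag{20}$$

We have $N_k(t)-N_k(s)\le|k_\parallel|(t-s)$, and $\partial_r\varphi\le3\lambda$ for $r\geq1$. So (20) implies $w_k(t)\lesssim e^{4\lambda|k_\parallel|(t-s)}w_k(s)$. Lemma 4 therefore applies to (3), and

$$Y(t_1)\lesssim\big\|w_k(t)\,\hat g(0,k,\eta_k(t))\big\|_{L^2_t\ell^2_k}+\big\||k|^{-1}w_k\mathcal N_k\big\|_{L^2_t\ell^2_k}.$$

The expression in the first norm is $O(\varepsilon\tau^2N^{24}e^{-\lambda N^\gamma})$. By (7) this is $O(\varepsilon\tau^{-1}|k|^{-2})$, so the first norm is $O(\varepsilon)$.

For the second norm, use (4), (20), and (8) with $N\le N_l(s)+M$. This gives

$$|k|^{-1}w_k(t)|\mathcal N_k(t)|\lesssim\sum_{l\ne0}\int_0^t(\mathcal K_1+\mathcal K_2)\,c_{k-l}(s)\,u_l(s)\,ds,$$

where

$$\mathcal K_1=\frac{e^{-Q/2}|\xi_k(t-s)|}{|k|\,N_l(s)^{24}},\qquad \mathcal K_2=\frac{e^{-Q/2}|\xi_k(t-s)|}{|k|\,M^{24}}.$$

By (7), (11) and $|\xi_k(t-s)|\le|k|\tau$,

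$$\mathcal K_1\lesssim\tau^{-1}(1+s)^{-1}|l|^{-2}.$$

Take the $\ell^2_k$ norm using (15), and then apply Cauchy–Schwarz in $(l,s)$. The contribution of $\mathcal K_1$ is $O(\bar XY)$.

By Lemma 5,

$$\mathcal K_2\lesssim\frac{\min(\beta_k,\beta_l)}{|k|}\,\langle k-l\rangle^{-5}\,\langle\eta_k(t)-\eta_l(s)\rangle^{-4}.$$

Apply Lemma 3 once in $t$ and once in $s$:

$$\sum_k\int\mathcal K_2\,dt\lesssim\sum_k\langle k-l\rangle^{-5}\lesssim1,\qquad \sum_l\int\mathcal K_2\,ds\lesssim\sum_l\frac{|l|}{|k|}\langle k-l\rangle^{-5}\lesssim1.$$

Since $c_{k-l}\lesssim\bar X$, Schur's test bounds the contribution of $\mathcal K_2$ by $O(\bar XY)$. This proves (19).

### Step 3. Conclusion

Decrease $\varepsilon_1$ if necessary, and take $\varepsilon\ll\varepsilon_1$. As long as $\mathcal F,Y\le\varepsilon_1$, estimates (15), (16) and (19) give $X+\mathcal F+Y\lesssim\varepsilon$. By continuity, this bound holds for all time.

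By (5), $\langle v\rangle^2\partial_tg$ is bounded in every $H^s$, uniformly in $L$. A subsequence therefore converges locally smoothly in $(z,v)$ as $L\to\infty$, uniformly on bounded time intervals. The weight $\langle v\rangle^2$ controls the $L^1$ tails, so the densities converge too. The limit solves (1) and satisfies $X\lesssim\varepsilon$.

Uniqueness follows from the estimate for the difference $h=F_1-F_2$ of two solutions:

$$\frac d{dt}\|\langle v\rangle^2h\|_{L^2}\lesssim\big(\|E[F_1]\|_{L^\infty}+\|\langle v\rangle^2\nabla_vF_2\|_{L^\infty_xL^2_v}\big)\|\langle v\rangle^2h\|_{L^2}.$$

By (15), $|\rho_k(t)|\lesssim\varepsilon N_k^{-24}e^{-\lambda N_k^\gamma}$. With (7), this gives the stated bounds on $\rho_k$ and $E$. Finally, (5) gives

$$\|\partial_tg\|_{\lambda/2,\gamma}\lesssim\tau\sum_le^{\lambda N_l^\gamma/2}|E_l|\lesssim\varepsilon e^{-ct^{\gamma/3}}.$$

Since $f(t)\circ\Phi_t(x,v)=g(t,x-S(0)v,v)$, the scattering statement follows. ∎

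## 5. The Maxwellian dielectric function

Let $\chi(u)=(2\pi)^{-1/2}e^{-u^2/2}$. For real $u$, let

$$Z(u)=i\int_0^\infty e^{ius-s^2/2}ds=\int_{\mathbb R-i}\frac{\chi(w)}{w-u}\,dw .$$

The first formula shows that

$$\operatorname{Im}Z=\pi\chi>0,\qquad Z(-u)=-\overline{Z(u)},\qquad \operatorname{Re}Z(1)<0,\qquad Z(u)=-\frac1u+O(u^{-2})\ \ (|u|\to\infty).$$

**Lemma 6 (one resonance at a time).** *Let $P$ be continuous and $T$-periodic, and put $P_n=T^{-1}\int_0^TPe^{inbt}dt$. If $0<\kappa\le1$ and $\omega=nb+\kappa u$ is real with $|\kappa u|\le b/2$, then*

$$\int_0^\infty e^{i\omega t-\kappa^2t^2/2}P(t)\,dt=-\frac{iP_n}{\kappa}Z(u)+O_b\big(\|P\|_{L^1(0,T)}\big).$$

*Proof.* Let $H(z)$ be the right side of (2). We have $e^{-\kappa^2t^2/2}=\int_{\mathbb R-i}\chi(w)e^{-i\kappa wt}dw$. So the integral in the lemma equals

$$\int_{\mathbb R-i}\chi(w)H(\omega-\kappa w)\,dw.$$

The polar part of $H$ at $nb$ is $iP_n/(z-nb)$, and it yields the main term.

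The remainder $H(z)-iP_n/(z-nb)$ is holomorphic on the rectangle $|\operatorname{Re}z-nb|\le3b/4$, $|\operatorname{Im}z|\le1$. By the maximum principle it is $O_b(\|P\|_{L^1})$ there.

On the rest of the line $\operatorname{Im}z=\kappa$, the remainder is $O_b(\|P\|_{L^1}/\kappa)$. This part has $|\operatorname{Re}w|\ge b/(4\kappa)$, where $|\chi|$ has integral $O_b(\kappa)$. ∎

For the rest of this section, $\mu=\mu_0$ and $k_\parallel\neq0$. Since $K_{-k}=K_k$, we assume $\kappa=k_\parallel>0$. Put

$$q(t)=\tfrac12|\xi_k(t)_\perp|^2=\frac{|k_\perp|^2}{b^2}(1-\cos bt),\qquad \Gamma_n=\frac1T\int_0^Te^{-q}e^{inbt}dt .$$

Expanding the exponential shows that $\Gamma_n=\Gamma_{-n}\ge0$, and $\sum_n\Gamma_n=e^{-q(0)}=1$. We have

$$K_k(t)=|k|^{-2}(\kappa^2t+q')\,e^{-q-\kappa^2t^2/2}.$$

The term containing $\kappa^2t$ has $L^1$ norm at most $|k|^{-2}$. For the other term, apply Lemma 6 to $P=-(e^{-q})'$. It satisfies $\|P\|_{L^1(0,T)}\le2$ and $P_n=inb\Gamma_n$. Thus, for $\kappa\le1$ and $|\kappa u|\le b/2$,

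$$D_k(nb+\kappa u)=1+\Lambda Z(u)+O(|k|^{-2}),\qquad \Lambda=\frac{nb\,\Gamma_n}{\kappa|k|^2},\qquad|\Lambda|\le\frac{2}{T\beta_k}. \tag{21}$$

There is also an exact formula. The function

$$p(y)=\kappa^{-1}\sum_n\Gamma_n\,\chi\big((y-nb)/\kappa\big)$$

is positive, even and Schwartz. Its Fourier transform is $\hat p=e^{-q-\kappa^2t^2/2}$, and $K_k=-|k|^{-2}\hat p\,'$. Hence, for $\operatorname{Im}\omega>0$,

$$D_k(\omega)=1+\frac1{|k|^2}\int\frac{y\,p(y)}{y-\omega}dy=1+\frac1{|k|^2}\int\frac{y^2p(y)}{y^2-\omega^2}dy. \tag{22}$$

Letting the damping $\operatorname{Im}\omega$ tend to zero gives

$$\operatorname{Im}D_k(\omega)=\pi|k|^{-2}\omega\,p(\omega)\qquad(\omega\in\mathbb R). \tag{23}$$

**Proposition 7.** *If $\mathbf e$ is badly approximable, then $\mu_0$ satisfies (P).*

*Proof.* By (22) and (23), $\operatorname{Im}D_k\ne0$ in the closed upper half-plane off the imaginary axis, and $D_k\geq1$ on that axis. Also $D_k\to1$ at infinity. So each $|D_k|$ has a positive infimum. By the maximum principle for $1/D_k$, it remains to find a uniform lower bound for real $\omega$ and large $|k|$.

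If $\kappa>1$, then (6) gives $|D_k-1|\lesssim|k|^{-2}$.

If $\kappa\le1$, use (21), in which $\Lambda$ ranges over a bounded real interval. On that interval $|1+\Lambda Z(u)|$ is bounded below by compactness, because $\operatorname{Im}Z>0$ and $Z(\pm\infty)=0$. ∎

Theorem 2 and Proposition 7 give the upper bound in Theorem 1(a).

### The lower bound in Theorem 1(a)

Let $t$ be large and put $n=\lceil t^{1/3}\rceil$. By the pigeonhole principle, there is $k\ne0$ with $|k|\lesssim n$ and $|k_\parallel|\lesssim n^{-2}$. Bad approximability gives $|k_\parallel|\gtrsim n^{-2}$. Hence $|k_\parallel|t\asymp n$ and $|\xi_k(2t)|\lesssim n$.

Take

$$f_0=\delta\,\mu_0(v)\cos\big(k\cdot x+\xi_k(2t)\cdot v\big).$$

Then $\|f_0\|_{\lambda_0,\gamma}\le\delta e^{C_1n^\gamma}$. Choose $\delta=e^{-3C_1n^\gamma}$, so that $\|f_0\|_{\lambda_0,\gamma}\le\delta^{2/3}\le\varepsilon$.

Evaluate (3) at time $2t$. The first term on the right equals $\delta/2$. By Theorem 2,

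$$|\mathcal N_k(2t)|\le2t|k|\int_0^{2t}\|E\|_{L^\infty}\|f\|_{L^1}\,ds\lesssim n^4\delta^{4/3}=o(\delta).$$

Moreover $\|K_k\|_{L^1}\lesssim1$, and

$$\int_t^\infty|K_k|\,ds\le\int_t^\infty se^{-k_\parallel^2s^2/2}ds\lesssim n^4e^{-cn^2}=o(\delta).$$

It follows that $\sup_{[t,2t]}|\rho_k|\gtrsim\delta$. Hence $\mathcal E_\varepsilon(t)\gtrsim\delta/n$, which completes the proof of Theorem 1(a). ∎

## 6. Proof of Theorem 1(b)

### 6.1. A perpendicular lattice vector

Suppose $k\ne0$ and $k_\parallel=0$. Let $E=-\nabla\psi$, where $\psi$ is a function of $k\cdot x$. Then both $|v|^2/2+\psi$ and $k\cdot(x+b^{-2}Jv)$ are constant along characteristics. So

$$F=\mu_0(v)\,e^{-\psi(x)}\Big(1+\delta\cos\big(k\cdot(x+b^{-2}Jv)\big)\Big)$$

is a stationary solution of the Vlasov equation. With $\delta'=\delta e^{-|k|^2/(2b^2)}$, Poisson's equation becomes

$$\psi=(1-\Delta)^{-1}\big[e^{-\psi}-1+\psi+\delta'e^{-\psi}\cos(k\cdot x)\big].$$

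Consider the Banach algebra of real functions $\sum_j\psi_je^{ijk\cdot x}$ with norm $\sum_je^{\lambda_0|jk|}|\psi_j|$. For small $\delta$, the right side is a contraction on a small ball. Its fixed point is

$$\psi=\frac{\delta'\cos(k\cdot x)}{1+|k|^2}+O(\delta^2),$$

which is not constant. Thus $F$ is a positive steady state with $E\ne0$ and $\|F-\mu_0\|_{\lambda_0,\gamma}=O(\delta)$. Integrating Poisson's equation shows that it has mass one. This proves (b) in this case.

### 6.2. Unstable equilibria near the Maxwellian

Now suppose that $k_\parallel\ne0$ for all $k\ne0$, but $\inf\beta_k=0$. Choose a sequence of $k$ with $\kappa=k_\parallel>0$ and $\kappa|k|^2\to0$. Then $|k|\to\infty$. All limits below are along this sequence.

We find an extremely weakly damped wave of the Maxwellian and destabilize it with two small ring distributions. Rings are a classical source of cyclotron instability [DGH].

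Choose $n$ with $nb/|k_\perp|\to1/2$, and put $\tilde\Gamma_n=T^{-1}\int_0^Tqe^{-q}e^{inbt}dt$. Integrate over $[-T/2,T/2]$ and substitute $t=s/|k_\perp|$. There $q\ge2s^2/\pi^2$ and $q\to s^2/2$. Dominated convergence gives

$$T|k_\perp|\Gamma_n\to\int e^{-s^2/2+is/2}ds=\sqrt{2\pi}\,e^{-1/8},\qquad \frac{\tilde\Gamma_n}{\Gamma_n}\to\frac38 .$$

So in (21) we have $\Lambda\asymp(\kappa|k|^2)^{-1}\to\infty$ and $\kappa\Lambda\to0$.

By (21), uniformly for $u\in[\Lambda/2,2\Lambda]$,

$$\operatorname{Re}D_k(nb+\kappa u)=1-\Lambda/u+o(1).$$

Hence this real part vanishes at some $u_0\in[\Lambda/2,2\Lambda]$. Put $\omega_0=nb+\kappa u_0$. By (23), $D_k(\omega_0)=id$ with $d>0$.

Every harmonic other than $nb$ lies at distance at least $b/2$ from $\omega_0$. Therefore

$$d\lesssim\Lambda\,\chi(\Lambda/2)+\kappa^{-1}\chi\big(b/(2\kappa)\big)\lesssim\Lambda e^{-\Lambda^2/8}. \tag{24}$$

The last step uses $b/\kappa\ge\Lambda$ and the fact that $s\chi(s)$ decreases for $s\ge1$.

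Define two nonnegative equilibria by

$$\mu_\pm(v)=\tfrac12|v_\perp|^2\,\mu_0\big(v-(u_0\mp1)\mathbf e\big).$$

They satisfy $\|\mu_\pm\|_{\lambda_0,\gamma}\lesssim\Lambda^2$. Their kernels are

$$K_k^\pm(t)=|k|^{-2}(\kappa^2t+q')(1-q)\,e^{-q-\kappa^2t^2/2}\,e^{-i\kappa(u_0\mp1)t}.$$

Apply Lemma 6 at the frequency $nb\pm\kappa$ with $P=(qe^{-q})'$. Here $\|P\|_{L^1(0,T)}\le2$ and $P_n=-inb\tilde\Gamma_n$. The corresponding dielectric functions satisfy

$$D_k^\pm(\omega_0)=-\tfrac38\Lambda\big(Z(\pm1)+o(1)\big).$$

The numbers $Z(1)$ and $Z(-1)$ are linearly independent over $\mathbb R$, and their sum is $2\pi i\chi(1)$. So at $\omega=\omega_0$ the equation

$$D_k(\omega)+\delta_+D_k^+(\omega)+\delta_-D_k^-(\omega)=0 \tag{25}$$

is an invertible real $2\times2$ system for $(\delta_+,\delta_-)$. Its solution is

$$\delta_\pm=(1+o(1))\frac{4d}{3\pi\chi(1)\Lambda}>0.$$

By continuity and (24), we can move $\omega$ slightly into the open upper half-plane and still solve (25) with $0<\delta_\pm\lesssim e^{-\Lambda^2/8}$. Put

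$$\mu_*=\frac{\mu_0+\delta_+\mu_++\delta_-\mu_-}{1+\delta_++\delta_-}.$$

This is an equilibrium with $\mu_*\ge\mu_0/2$, and

$$\|\mu_*-\mu_0\|_{\lambda_0,\gamma}\lesssim\Lambda^2e^{-\Lambda^2/8}\to0.$$

By (25), its dielectric function has a zero with $\operatorname{Im}\omega>0$.

### 6.3. Nonlinear instability

Given $\varepsilon>0$, fix such $k$ and $\mu_*$ with $\|\mu_*-\mu_0\|_{\lambda_0,\gamma}\le\varepsilon/2$. From now on $K$, $D$ and $f=F-\mu_*$ refer to $\mu_*$, and constants may depend on $\mu_*$ and $k$.

We may assume that all data in the definition of $\mathcal E_\varepsilon$ have global solutions, since otherwise $\mathcal E_\varepsilon=\infty$. We use a bootstrap in the spirit of [GS].

**The linear problem.** Let $\sigma_*>0$ be the supremum of $\operatorname{Im}\omega$ over the zeros of all $D_{jk}$, $j\in\mathbb Z\setminus0$. It is finite because $|K_{jk}(t)|\le t$. After replacing $k$ by a multiple, we can choose $\omega_*$ and $\sigma$ such that

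$$D_k(\omega_*)=0,\qquad \sigma_*/2<\sigma<\operatorname{Im}\omega_*.$$

Let $G_j$ be the resolvent kernel of $K_{jk}$, so that $y+K_{jk}*y=H$ is solved by $y=H-G_j*H$. We use the Paley–Wiener theorem for Volterra equations [GLS, Ch. 2, Thm. 4.1]: if $K\in L^1(\mathbb R_+)$ and $1+\int_0^\infty e^{i\omega t}K\,dt$ has no zero in $\operatorname{Im}\omega\ge0$, then the resolvent kernel of $K$ is in $L^1$.

Since $2\sigma>\sigma_*$, this gives $e^{-2\sigma t}G_j\in L^1$ for each $j$. For large $|j|$, (6) and a Neumann series give $\|G_j\|_{L^1}\lesssim j^{-2}$. Therefore

$$\sum_{j\ne0}\|e^{-2\sigma t}G_j\|_{L^1}<\infty. \tag{26}$$

Let $h=\mu_0(v)\cos(k\cdot x+\eta\cdot v)$, so that $\hat h(k,\xi_k(t))=\frac12e^{-|\xi_k(t)-\eta|^2/2}$. Choose $\eta$ such that

$$\int_0^\infty e^{i\omega_*t}\,\hat h(k,\xi_k(t))\,dt\ne0. \tag{27}$$

This is possible because the integral of the left side over $\eta\in\mathbb R^3$ is a nonzero multiple of $1/\omega_*$.

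Let $E^{\rm lin}$ be the field of the linearized solution with datum $h$. It has only the modes $\pm k$. Put

$$\ell(t)=\|E^{\rm lin}(t)\|_{L^\infty}=\sqrt2\,\|E^{\rm lin}(t)\|_{L^2}.$$

The function $e^{-\sigma t}\ell(t)$ is unbounded. Otherwise we could take the Fourier–Laplace transform of the linear Volterra equation at $\omega_*$, and $D_k(\omega_*)=0$ would contradict (27).

So there are times $t_n\to\infty$ with

$$\max_{t\le t_n}e^{-\sigma t}\ell(t)=e^{-\sigma t_n}\ell(t_n)\ge1.$$

Fix a small $c_0>0$ and put $\delta_n=c_0/\ell(t_n)$. Then

$$\delta_n\le c_0e^{-\sigma t_n},\qquad \delta_n\ell(t)\le c_0e^{\sigma(t-t_n)}\quad(t\le t_n). \tag{28}$$

**The nonlinear problem.** For large $n$, the datum $\mu_*+\delta_nh$ is positive and lies within $\varepsilon$ of $\mu_0$. By uniqueness and translation invariance, its solution has only the spatial modes $jk$. Define

$$W(t,x)=-\frac{k}{|k|^2}\int_0^t\!\!\int\xi_k(t-s)\cdot(Ef)\big(s,\Phi_{s-t}(x,v)\big)\,dv\,ds .$$

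Since $\xi_{jk}=j\xi_k$, equation (3) gives

$$(E-\delta_nE^{\rm lin})_{jk}=W_{jk}-G_j*W_{jk}\qquad(j\ne0). \tag{29}$$

Suppose that $\|E(s)\|_{L^\infty}\le2c_0e^{\sigma(s-t_n)}$ on $[0,t]$, where $t\le t_n$. Along the characteristics of (1), $|v|$ changes by at most $2c_0/\sigma\le1$, and $df/ds=-E\cdot\nabla\mu_*$. With (28), this gives for $s\le t$

$$\|\langle v\rangle^4f(s)\|_{L^\infty}\lesssim c_0e^{\sigma(s-t_n)},\qquad\text{and hence}\qquad\|W(s)\|_{L^\infty}\lesssim c_0^2e^{2\sigma(s-t_n)}.$$

By (26) and (29),

$$\|E(t)-\delta_nE^{\rm lin}(t)\|_{L^\infty}\le Cc_0^2e^{2\sigma(t-t_n)}\le\tfrac12c_0e^{\sigma(t-t_n)},$$

provided $c_0$ is small, independently of $n$. Together with (28), this improves the assumed bound. The bound therefore holds up to $t_n$, and

$$\|E(t_n)\|_{L^2}\ge\frac{c_0}{\sqrt2}-\frac{c_0}2\ge\frac{c_0}5 .$$

Since $\delta_n\to0$, the equilibrium $\mu_*$ is nonlinearly unstable. Since $t_n\to\infty$, we have $\mathcal E_\varepsilon(t)\ge c_0/5$ for all $t$. This completes the proof of Theorem 1. ∎
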